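\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\de}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

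\begin{document}

\title[Quasi-periodic exceptional domains]
{Non-periodic electrostatic equilibria and quasi-periodic exceptional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Overdetermined problems, exceptional domains, electrostatic equilibrium, small divisors}

\begin{abstract}
Fall, Minlend and Weth found small periodic perturbations of the round cylinder in $\R^3$ on which the constant charge distribution is an electrostatic equilibrium. We show that a surface of revolution with this property need not be periodic, even if it lies between two coaxial cylinders. More precisely, for $3\le N\le 6$ and every Bruno vector $\omega\in\R^2$, we construct an analytic family of exceptional domains $\{|z|>\vp(t)\}\subset\R^{N-1}\times\R$ whose profiles $\vp$ are quasi-periodic with frequency vector $\omega$. We also obtain periodic profiles with any prescribed number of necks in a minimal period.
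\end{abstract}
\maketitle

\textbf{MSC 2020}: 35N25, 35R35, 35B15, 35B32, 37K55

\section{Introduction and main results}

A smooth domain $\Omega\subset\R^N$ is said to be \emph{exceptional} if the overdetermined problem
\begin{equation}\label{eq:main}
\Delta u=0,\quad u>0\quad\text{in }\Omega,\qquad\qquad u=0,\quad|\nabla u|=1\quad\text{on }\de\Omega
\end{equation}
has a solution. Extended by zero, $u$ is then an entire classical solution of the one-phase Bernoulli problem. The simplest examples are half-spaces and the exteriors of balls and of round cylinders.

The notion is due to Hauswirth, H\'elein and Pacard \cite{HHP}. Planar exceptional domains with finitely many boundary components were classified by Traizet \cite{Tr}, after work of Khavinson, Lundberg and Teodorescu \cite{KLT}. In higher dimensions, Reichel \cite{Re} proved that the ball is the only bounded regular conductor with constant equilibrium charge. Liu, Wang and Wei \cite{LWW} constructed exceptional domains of catenoid type.

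This paper is concerned with the domains
$$
\Omega_\vp:=\{(z,t)\in\R^{N-1}\times\R\,:\,|z|>\vp(t)\}
$$
with a bounded \emph{profile} $\vp:\R\to(0,\infty)$. For $N=3$, Fall, Minlend and Weth \cite[Theorem 1.1]{FMW} obtained a local branch of exceptional domains of this form which bifurcates from the exterior of a cylinder. On their boundaries the constant charge distribution is an \emph{electrostatic equilibrium}, in the sense that the potential
\begin{equation}\label{eq:pot}
U_\vp(x):=\frac1{4\pi}\int_{\de\Omega_\vp}\Bigl(\frac1{|x-x'|}-\frac1{|x'|}\Bigr)\,dS(x')
\end{equation}
is constant in the conductor $\R^3\setminus\Omega_\vp$. Minlend, Weth and Wu \cite{MWW} found the corresponding branch for $N\ge4$. Recently, Basulto and Kamburov \cite{BK} extended the construction to other product solutions, including the product of the planar example of \cite{HHP} with a line.

All these domains are periodic in $t$. The profiles in \cite{FMW,MWW} are close to constants and have one \emph{neck}, that is, one local minimum, per period. They resemble the unduloids of Delaunay. By a theorem of Korevaar, Kusner and Solomon \cite{KKS}, unduloids and cylinders are the only noncompact, connected, properly embedded surfaces of constant mean curvature in a solid cylinder of $\R^3$. One might therefore expect every bounded profile of an exceptional domain to be periodic. We show that this is false.

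Recall that $\omega\in\R^2$ is a \emph{Bruno vector} if its components are rationally independent and
$$
\sum_{k\ge1}2^{-k}\log\max\bigl\{|\omega\cdot n|^{-1}:\ n\in\Z^2,\ 0<|n|\le2^k\bigr\}<\infty .
$$
Every Diophantine vector, and hence almost every vector, has this property. We write $\T=\R/2\pi\Z$.

\begin{Theorem}\label{thm1}
Let $3\le N\le6$, and let $\omega\in\R^2$ be a Bruno vector. There exist $\e_0>0$ and a real analytic map
$$
(-\e_0,\e_0)\times\T^2\to(0,\infty),\qquad(\e,x)\mapsto\Phi_\e(x),
$$
such that for all $\e$ and $x$ the profile $\vp(t)=\Phi_\e(x+t\omega)$ has the following properties.
\begin{itemize}
\item[(i)] The domain $\Omega_\vp\subset\R^N$ is exceptional. If $N=3$, the constant charge distribution on $\de\Omega_\vp$ is an electrostatic equilibrium.
\item[(ii)] For $\e=0$, $\vp$ is periodic and nonconstant. For $\e\ne0$, the Fourier exponents of $\vp$ generate the group $\Z\omega_1+\Z\omega_2$. In particular, $\vp$ is then not periodic.
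\end{itemize}
\end{Theorem}

The analogy with Delaunay surfaces fails among periodic profiles as well.

\begin{Theorem}\label{thm2}
Let $3\le N\le6$. For every integer $k\ge2$ there is a periodic, real analytic profile $\vp$ which satisfies Theorem~\ref{thm1}(i) and has exactly $k$ necks in a minimal period.
\end{Theorem}

The restriction $N\le6$ enters only through the instability of thin necks in Lemma~\ref{lem:unstable}. It agrees with the range in which the axially symmetric one-phase cone is unstable \cite{CJK}; in $\R^7$ this cone is minimizing \cite{DJ}. We do not know whether the theorems hold for $N\ge7$, or whether the Bruno condition is necessary.

The proofs have two parts. In the first, we continue the branch of \cite{FMW,MWW} until new Bloch waves appear in the kernel of the linearized operator. To force their appearance we test the second variation with multiples of the radial derivative of $u$, as Fern\'andez-Real and Ros-Oton \cite{FR} did for stable axially symmetric solutions. The reflection symmetries turn the Bloch forms into a linear pencil. This lets us locate periodic solutions with exactly one pair of nontrivial Floquet exponents, and all the nondegeneracy conditions we need are verified there without computation.

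The idea of deducing subharmonic bifurcation from a growing Morse index comes from the work of Buffoni, Dancer and Toland \cite{BDT} on Stokes waves; see also Kozlov \cite{Ko}. Quasi-periodic bifurcations from periodic water waves were computed by Wilkening and Zhao \cite{WZ}; for gravity--capillary waves see also \cite{GC}.

The second part is a Newton scheme with small divisors. We factor the linearized operator by means of the derivatives of the approximate solution. This device is taken from Lagrangian KAM theory \cite{SZ,LM}, and de la Llave \cite{dL} used it for long-range interactions. Here the interaction is given by the Dirichlet-to-Neumann map of the exterior of a cylinder, whose symbol for $N=3$ behaves like $1/\log(1/|\xi|)$ near $\xi=0$. It is thus not even H\"older continuous at the point where the small divisors accumulate. The factorization survives because the functions by which we factor have no zero frequency.

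In Section~\ref{s:op} we rewrite \eqref{eq:main} as an equation $\cF=0$ on a strip. Section~\ref{s:est} contains estimates for periodic solutions. The linearization of $\cF$ is studied at periodic solutions in Section~\ref{s:lin} and at quasi-periodic functions in Section~\ref{s:qp}. Both theorems are proved in Section~\ref{s:ex}. The appendix contains the facts on Bessel functions that we use.

\section{Representation of the problem by a nonlinear operator $\cF$}\label{s:op}

We put $m=N-2\in\{1,2,3,4\}$ and $r=|z|$, so that $\Delta=\de_r^2+\frac mr\de_r+\de_t^2$ on axially symmetric functions. With the modified Bessel function $K_{(m-1)/2}$, let
$$
\sk(x):=x^{(1-m)/2}K_{(m-1)/2}(x),\qquad B(x):=-\frac{x\sk'(x)}{\sk(x)},\qquad B(0):=m-1 .
$$
By Lemma~\ref{lem:bessel} there is a unique $\rho_*>0$ with $B(\rho_*)=m$. A large radius $R$ will be fixed after Lemma~\ref{lem:apriori}. We denote by $\Lambda$ the Fourier multiplier in $t$ with symbol
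$$
\Lambda(\xi):=R^{m-1}B(R|\xi|).
$$

We describe $u$ in $\{\vp(t)\le r\le R\}$ by a single function $f(y,t)$ on $[0,1]\times\R$, through
\begin{equation}\label{eq:change}
r=R-(1-y)f,\qquad u=yf,\qquad\vp=R-f(0,\cdot).
\end{equation}
We call $f$ \emph{admissible} if $f$, $\vp$ and $r_y=f-(1-y)f_y$ have positive infima. Every smooth periodic $u$ with $u_r>0$ and $u=0$ on $\{r=\vp\}$ arises in this way, with $y=u/(u+R-r)$. Differentiating \eqref{eq:change}, we get $u_r=(f+yf_y)/r_y$ and $u_t=ff_t/r_y$. Likewise, a variation $w$ of $f$ produces, at fixed $(r,t)$, the variation
\begin{equation}\label{eq:vw}
v=fw/r_y
\end{equation}
of $u$. The energy density $\frac12(|\nabla u|^2+1)r^m\,dr\,dt$ becomes $\cL\,dy\,dt$, with the rational function
$$
\cL(y,f,f_y,f_t):=\frac{r^m}2\Bigl(\frac{(f+yf_y)^2+f^2f_t^2}{r_y}+r_y\Bigr).
$$
For a parameter $\kappa$ we define
$$
\cF(f,\kappa):=\Bigl(\cL_f-\de_y\cL_{f_y}-\de_t\cL_{f_t},\ \ -\cL_{f_y}\big|_{y=0},\ \ (\cL_{f_y}+\Lambda f)\big|_{y=1}-R^{m-1}\kappa\Bigr).
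$$
By a \emph{solution} we mean a zero of $\cF$ with $\kappa>0$ and $f\in H^4_{loc}([0,1]\times\R)$ admissible. Let $g(r)=\log r$ if $m=1$, and $g=1/(m-1)$ if $m\ge2$.

\begin{Lemma}\label{lem:equiv}
Let $(f,\kappa)$ be a solution with $f(1,t)=\sum c_\xi e^{i\xi t}$ and $\sum(1+|\xi|)|c_\xi|<\infty$. Then $u$ extends to a solution of \eqref{eq:main} in $\Omega_\vp$.
\end{Lemma}

\begin{proof}
We have $\cL_{f_y}=r^m\bigl(yu_r+\frac{1-y}2(|\nabla u|^2-1)\bigr)$. Together with \eqref{eq:vw} and the first variation of the energy, this gives
\begin{equation}\label{eq:euler}
\cF(f,\kappa)=\Bigl(-r^mf\Delta u,\ \ \tfrac12\vp^m(1-|\nabla u|^2)\big|_{r=\vp},\ \ (R^mu_r+\Lambda u)\big|_{r=R}-R^{m-1}\kappa\Bigr).
\end{equation}
For $r\ge R$ we set
\begin{equation}\label{eq:ext}
u=\kappa\bigl(g(r)-g(R)(r/R)^{1-m}\bigr)+\sum c_\xi\frac{\sk(|\xi|r)}{\sk(|\xi|R)}e^{i\xi t},
\end{equation}
where the quotient means $(r/R)^{1-m}$ if $\xi=0$. This function is harmonic, and by \eqref{eq:euler} the two pieces of $u$ match to first order on $\{r=R\}$. Since $B\ge m-1$, the sum is $O(r^{1-m})$, so $u>0$ for large $r$. As $u>0$ for $\vp<r\le R$, the maximum principle gives $u>0$ in $\Omega_\vp$.
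\end{proof}

By \cite{KN}, $\vp$ and $f$ are then real analytic. On $\de\Omega_\vp$ let $\nu=\nabla u$, and let $H=-u_{\nu\nu}$ be the mean curvature. Since $|\nabla u|=1$ there, we have $D^2u\,\nu=-H\nu$. Linearizing \eqref{eq:euler} at a solution, we find that $L:=\de_f\cF(f,\kappa)$ is given by
\begin{equation}\label{eq:L}
Lw=\bigl(-r^mf\Delta v,\ -\vp^m(\de_\nu v+Hv),\ R^mv_r+\Lambda v\bigr)
\end{equation}
with $v$ as in \eqref{eq:vw}. We always extend $v$ to $r\ge R$ by the formula \eqref{eq:ext} with $\kappa=0$. We also note that
\begin{equation}\label{eq:robin}
\de_\nu v+Hv=0\quad\text{on }\de\Omega_\vp\qquad\text{for }v=u_r,\quad v=u_t,\quad v=u-ru_r-tu_t .
\end{equation}
Each constant profile $\vp\equiv\rho<R$ gives a solution with $\kappa=\rho$. We denote the one with $\rho=\rho_*$ by $P_*$.

\section{Estimates for periodic solutions}\label{s:est}

Consider a solution which is even and $2\pi$-periodic in $t$. By \eqref{eq:ext}, $u-\kappa g$ is a multiple of $r^{1-m}$ plus a function that decays exponentially with all its derivatives. Let
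$$
D:=\{(r,t):\ r>\vp(t),\ 0<t<\pi\}.
$$
Its boundary consists of an arc $\Sigma$ of the graph of $\vp$ and of two closed half-lines $\Gamma_0\subset\{t=0\}$ and $\Gamma_\pi\subset\{t=\pi\}$. With $dx=r^m\,dr\,dt$ and $dS=\vp^m\sqrt{1+\vp'^2}\,dt$, the second variation (see \cite{CJK}) is
$$
Q(v,v'):=\int_D\nabla v\cdot\nabla v'\,dx-\int_\Sigma Hvv'\,dS,\qquad Q(v):=Q(v,v).
$$
It is defined on the completion $\cH$ of $C_c^\infty(\overline D,\R)$ with respect to $\int_D|\nabla v|^2dx+\int_\Sigma v^2dS$. This space contains $r^{1-m}$.

Let $\cP$ be the set of even $2\pi$-periodic solutions whose profile is nonconstant and nondecreasing on $[0,\pi]$. We write $\vp_0=\vp(0)$ and $\vp_\pi=\vp(\pi)$.

\begin{Lemma}\label{lem:apriori}
Every solution in $\cP$ has the following properties.
\begin{itemize}
\item[(i)] $u_{tt}<0$ on $\Gamma_0$ and $u_{tt}>0$ on $\Gamma_\pi$. Moreover, $\vp'>0$ on $(0,\pi)$ and $\vp''(0)>0>\vp''(\pi)$.
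\item[(ii)] $|\nabla u|\le1$ and $\vp_0^m\le r^mu_r\le\vp_\pi^m$.
\item[(iii)] $\vp(t)\le\vp_0+(m+1)|t|$, and $\vp_\pi\le C_1$ with $C_1$ depending only on $m$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The harmonic function $u_t$ vanishes on $\Gamma_0\cup\Gamma_\pi$ and at infinity, and $u_t=-\vp'u_r\le0$ on $\Sigma$. Thus $u_t<0$ in $D$. Hopf's lemma and \eqref{eq:robin} give the claims away from the two corners. If $u_{tt}$ vanished at a corner, then so would all first and second derivatives of $u_t$, by oddness and by differentiating \eqref{eq:robin} along $\Sigma$. This contradicts Serrin's corner lemma \cite{Se}. Finally, $\vp''=-u_{tt}$ at the corners.

(ii) The function $|\nabla u|^2$ is subharmonic and tends to zero at infinity. Hence $|\nabla u|\le1$ and $H\ge0$. On $\Sigma$ we have $r^mu_r=\vp^m/\sqrt{1+\vp'^2}$. The derivative of this expression is $\vp^m\vp'H\ge0$, so the bounds hold on $\Sigma$. They extend to $D$ by the maximum principle, since $r^mu_r$ is a bounded periodic solution of $h_{rr}-\frac mrh_r+h_{tt}=0$, and the solution $r^{m+1}$ is a barrier at infinity.

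(iii) Let $0<\tau\le\pi$. The divergence theorem for $\nabla u$ in $D\cap\{r<\vp(\tau)\}$ gives
$$
\frac{\vp(\tau)^{m+1}-\vp_0^{m+1}}{m+1}\le\int_0^\tau\vp^m\sqrt{1+\vp'^2}\,dt=\vp(\tau)^m\int_0^\tau u_r(\vp(\tau),t)\,dt\le\vp(\tau)^m\tau,
$$
and the first bound follows. Next, $\Delta u_r=mr^{-2}u_r$ and \eqref{eq:robin} imply
\begin{equation}\label{eq:ground}
Q(u_r\zeta)=\int_Du_r^2\Bigl(|\nabla\zeta|^2-\frac m{r^2}\zeta^2\Bigr)dx .
\end{equation}
For $\zeta=u_t/u_r$ the left-hand side is zero. Each slice $\{t:(r,t)\in D\}$ is an interval $(0,\tau)$ with $\tau\le\pi$, and $\zeta(r,0)=0$. Hence $\int\zeta^2dt\le4\int\zeta_t^2dt$ on each slice, and (ii) gives $\vp_0^2\le4m(\vp_\pi/\vp_0)^{2m}$. Since $\vp_\pi\le\vp_0+(m+1)\pi$, both $\vp_0$ and $\vp_\pi$ are bounded.
\end{proof}

From now on $R:=1+\max\{C_1,\rho_*\}$.

\begin{Lemma}\label{lem:reg}
Let $c>0$. For solutions in $\cP$ with $\vp_0\ge c$, $f$ is uniformly admissible and bounded in every $C^k$, and $\kappa$ lies in a compact subset of $(0,\infty)$.
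\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}, $u_r$ lies between positive constants in $\{r\le2R\}$. So $\zeta=u_t/u_r$ is bounded there, and so is $\vp'=-\zeta|_{r=\vp}$. In the $(r,t)$-plane we have
$$
\operatorname{div}(r^mu_r^2\nabla\zeta)+mr^{m-2}u_r^2\zeta=0,\qquad\de_\nu\zeta=0\quad\text{on }\{r=\vp\}.
$$
The De Giorgi--Nash estimate for the conormal problem on Lipschitz domains bounds $\zeta$ in some $C^{0,\beta}$, and hence $\vp$ in $C^{1,\beta}$. By Schauder estimates, a bound for $\vp$ in $C^{k,\beta}$, $k\ge1$, gives one for $u$ and then for $\zeta$ in $C^{k,\beta}$, and thus one for $\vp$ in $C^{k+1,\beta}$. Finally, $\kappa$ is the mean of $ru_r+(m-1)u$ over $\{r=R\}$.
\end{proof}

\begin{Lemma}\label{lem:unstable}
There is $c_0>0$ such that, for every solution in $\cP$ with $\vp_0<c_0$, the form $Q$ is negative definite on a two-dimensional space of functions vanishing on $\Gamma_\pi$.
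\end{Lemma}

\begin{proof}
We dilate so that $\vp_0$ becomes $1$; the half-period becomes larger than $\pi/c_0$. Then $r^{-m}\le u_r\le1$ and $\vp(t)\le1+(m+1)|t|$. Let $x=(r,t)$ and $A_j=D\cap\{2^j<|x|<2^{j+1}\}$. We claim that for every $i\ge2$ there is $i'$, depending only on $i$ and $m$, with the following property: if $2^{i'}<\pi/c_0$, then $Q(u_r\zeta)<0$ for some Lipschitz function $\zeta$ supported in $\{2^i\le|x|\le2^{i'}\}$. Two applications of the claim, with disjoint annuli, prove the lemma.

For $i<k<l$ let $\zeta$ be the function $\min\{|x|^{m/2},2^{mk}|x|^{-m/2}\}$, cut off linearly in $A_i$ and in $A_l$. Since $m\le4$, on the annuli in between we have
\begin{equation}\label{eq:gain}
|\nabla\zeta|^2-\frac m{r^2}\zeta^2=\Bigl(\frac{m^2}{4|x|^2}-\frac m{r^2}\Bigr)\zeta^2\le-\frac{t^2}{|x|^4}\zeta^2 .
\end{equation}
We estimate the contributions to \eqref{eq:ground}, with constants depending only on $m$. That of $A_i$ is at most $C4^{mi}$. For $i<j<k$, the set $A_j$ contains the sector $0<t<r/(2m+2)$ of the annulus. Since $u_r\ge r^{-m}$, its contribution is at most $-c<0$. We fix $k$ so that $A_i,\dots,A_{k-1}$ together contribute at most $-1$.

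For $j>k$ let $\mu_j=2^{-(m+2)j}\int_{A_j}u_r^2\,dx\le C$. The contribution of $A_l$ is at most $C4^{mk}\mu_l$. Since $u_r\le1$, at least half of the integral defining $\mu_j$ comes from $\{t\ge c\mu_j2^j\}$. By \eqref{eq:gain}, $A_j$ therefore contributes at most $-c4^{mk}\mu_j^3$ for $k<j<l$. Put $\mu=(2C4^{mk})^{-1}$, and let $J$ be an integer with $c(J-1)\mu^3>C^2$. If $\mu_l\le\mu$ for some $l\in(k,k+J]$, we take this $l$. Otherwise we take $l=k+J$. In both cases $Q(u_r\zeta)<0$.
\end{proof}

\section{The linearization of $\cF$ at periodic solutions}\label{s:lin}

\subsection{Bloch eigenvalues}
For $\xi\in\R$, let $X^\xi$ be the space of complex functions $w\in H^4_{loc}([0,1]\times\R)$ with $w(y,t+2\pi)=e^{2\pi i\xi}w(y,t)$. Let $Y^\xi$ be the corresponding space of triples $F=(F^1,F^2,F^3)$ of class $H^2\times H^{5/2}\times H^{5/2}$. Norms are taken over one period and denoted by $\|\cdot\|$. We put
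$$
\la F,w\ra:=\int_0^1F^1w\,dy+F^2w|_{y=0}+F^3w|_{y=1},\qquad(F,w):=\frac1{2\pi}\int_0^{2\pi}\la F,\overline w\ra\,dt .
$$
Note that $\la F,w\ra$ is a function of $t$.

Let $L$ be the linearization at an even $2\pi$-periodic solution. By \eqref{eq:L}, $Lw=F$ is an exterior Robin problem for $v$, with a prescribed jump of $v_r$ across $\{r=R\}$. By standard elliptic theory, $L:X^\xi\to Y^\xi$ is symmetric and Fredholm of index zero, and
\begin{equation}\label{eq:ell}
\|w\|\le C\bigl(\|Lw\|+\|w\|_{L^2}\bigr)\qquad\text{uniformly in }\xi .
\end{equation}
With $\cT w:=(0,w|_{y=0},0)$, let $\lambda_1(\xi)\le\lambda_2(\xi)\le\dots$ be the eigenvalues of the Steklov problem $Lw=\lambda\cT w$ in $X^\xi$. They are even and $1$-periodic in $\xi$. The operator $e^{-i\xi t}Le^{i\xi t}$ depends analytically on $f$, continuously on $\xi$, and smoothly on $\xi\notin\Z$. Hence the $\lambda_j$ are continuous in $(f,\xi)$, and simple ones are smooth for $\xi\notin\Z$.

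For $\vp\equiv\rho$ the eigenvalues are
\begin{equation}\label{eq:cyl}
\rho^{m-1}\bigl(B(\rho|j+\xi|)-m\bigr),\qquad j\in\Z .
\end{equation}
In particular,
\begin{equation}\label{eq:Pstar}
\lambda_3>0\ \text{ on }(0,\tfrac12]\quad\text{and}\quad\lambda_4(0)>0\qquad\text{at }P_* .
\end{equation}

The conjugation $w\mapsto\overline{w(y,-t)}$ preserves $X^\xi$ and commutes with $L$. We may therefore compute the eigenvalues on its fixed points, which are determined by their restrictions to a half-period. Thus the $\lambda_j(\xi)$ are the min-max values of $Q(v)/\int_0^\pi|w(0,t)|^2dt$ on the real space
$$
\cH^\xi:=\{v\in\cH+i\cH:\ v\in\R\text{ on }\Gamma_0,\quad v\in e^{i\pi\xi}\R\text{ on }\Gamma_\pi\},
$$
where $Q(v):=Q(\operatorname{Re}v)+Q(\operatorname{Im}v)$. For $\xi=0$, real and imaginary parts correspond to even and odd periodic functions.

For the rest of this subsection the solution belongs to $\cP$. On $\cH$ we consider the linearly independent continuous functionals $\ell_j(v):=\int_{\Gamma_j}vu_{tt}r^m\,dr$, $j=0,\pi$. By \eqref{eq:robin},
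\begin{equation}\label{eq:Qut}
Q(v,u_t)=\ell_\pi(v)-\ell_0(v)\qquad\text{for }v\in\cH .
\end{equation}
We set
$$
V:=\ker\ell_0\cap\ker\ell_\pi,\qquad V_0:=\{v\in V:v|_{\Gamma_\pi}=0\},\qquad V_\pi:=\{v\in V:v|_{\Gamma_0}=0\}.
$$
The compactly supported elements of $V$ are dense in $V$. They belong to $V_0+V_\pi$, since $v=(1-\frac t\pi)v+\frac t\pi v$. On $(V_0/\R u_t)\times(V_\pi/\R u_t)$ we define the pencil
$$
q_\xi(v,v'):=Q(v)+Q(v')+2\cos(\pi\xi)\,Q(v,v').
$$

\begin{Lemma}\label{lem:pencil}
Let $0<\xi\le\frac12$.
\begin{itemize}
\item[(i)] The number of negative $\lambda_j(\xi)$ is two plus the index of $q_\xi$. The number of vanishing $\lambda_j(\xi)$ is the nullity of $q_\xi$.
\item[(ii)] If $\lambda_3(\xi')\ge0$ for some $\xi'\in(0,\xi)$, then $\lambda_3(\xi)>0$.
\item[(iii)] We have $\lambda_3\ge0$ on all of $(0,\frac12]$ if and only if $Q\ge0$ on $V$.
\end{itemize}
\end{Lemma}

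\begin{proof}
(i) The form $Q$ vanishes on the real plane $\C u_t\subset\cH^\xi$. By \eqref{eq:Qut}, the $Q$-orthogonal space of this plane is given by $\ell_0=\ell_\pi$. Since $\ell_0\in\R$ and $\ell_\pi\in e^{i\pi\xi}\R$, this means $\ell_0=\ell_\pi=0$, a condition of codimension two. So the plane meets the radical of $Q$ trivially. Passing to its orthogonal space and dividing by the plane thus lowers the index by two and preserves the nullity. The elements of the orthogonal space are uniquely of the form $v+e^{i\pi\xi}v'$ with $(v,v')\in V_0\times V_\pi$, and $Q(v+e^{i\pi\xi}v')=q_\xi(v,v')$.

(ii) We have $q_{\xi'}\ge0$, so $Q\ge0$ on $V_0$ and on $V_\pi$. Suppose $v\in V_0$ and $Q(v)=0$. Then $(v,0)$ lies in the radical of $q_{\xi'}$. Hence $Q(v,\cdot)$ vanishes on $V_0+V_\pi$, and so it is a combination of $\ell_0$ and $\ell_\pi$. This means that $v$ is harmonic and $v_t=cu_{tt}$ on $\Gamma_\pi$ for some $c$. Then $v-cu_t$ has zero Cauchy data on $\Gamma_\pi$, so $v=cu_t$. The same argument applies to $V_\pi$, and therefore $q_{1/2}$ is positive definite. Now $q_\xi$ is a convex combination of $q_{\xi'}$ and $q_{1/2}$ with positive weight on the latter.

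(iii) This follows from (i) and the identity $q_\xi(v,v')=(1-c)\bigl(Q(v)+Q(v')\bigr)+c\,Q(v+v')$ with $c=\cos\pi\xi$, letting $\xi\to0$ for the ``only if'' part.
\end{proof}

Real even elements of the kernel of $L$ in $X^0$ correspond to functions $v$ in the radical of $Q$ on $\cH$. For such $v$ we put $v_\infty=\lim_{r\to\infty}r^{m-1}v$. The mean of $v$ over $\{r=R\}$ is $R^{1-m}v_\infty$.

\begin{Lemma}\label{lem:kernel}
Suppose that $\lambda_3(\frac12)\ge0$. Then every nonzero $v$ in the radical of $Q$ on $\cH$ satisfies $\kappa v_\infty=\ell_\pi(v)\ne0$. In particular, this radical has dimension at most one. If $Q\ge0$ on $V$, then moreover $\lambda_4(0)>0$.
\end{Lemma}

\begin{proof}
The harmonic function $h=u-ru_r-tu_t$ satisfies \eqref{eq:robin}. We have $h_t=0$ on $\Gamma_0$, $h_t=-\pi u_{tt}$ on $\Gamma_\pi$, and $rh_r+(m-1)h\to\kappa$ as $r\to\infty$. Green's formula for $v$ and $h$ in $D$ gives $\kappa v_\infty=\ell_\pi(v)$. By \eqref{eq:Qut}, also $\ell_0(v)=\ell_\pi(v)$.

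Assume that these numbers vanish. By unique continuation $v\not\equiv0$ on $\Gamma_0$, so $v$ changes sign there by Lemma~\ref{lem:apriori}(i). Let $G_\pm$ be components of $\{\pm v>0\}\subset\overline D$ which meet $\Gamma_0$. We claim that neither meets $\Gamma_\pi$. Otherwise there is a compact path from $\Gamma_0$ to $\Gamma_\pi$ on which $\pm v\ge cr^{1-m}$ for some $c>0$. This path separates $\Sigma$ from infinity. After even reflection, the maximum principle extends the inequality to the unbounded region beyond the path, with $g$ as a barrier at infinity. This contradicts $v_\infty=0$.

Some nontrivial combination $\tilde v$ of $v1_{G_+}$ and $v1_{G_-}$ therefore lies in $V_0$. Since $Q(v1_{G_\pm})=Q(v,v1_{G_\pm})=0$, we have $Q(\tilde v)=0$. As $Q\ge0$ on $V_0$, the function $\tilde v$ is a minimizer and thus harmonic in $D$. It equals a nonzero multiple of $v$ on an open set, hence everywhere. So $v=v_t=0$ on $\Gamma_\pi$ and $v\equiv0$, a contradiction.

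Now let $Q\ge0$ on $V$. Then $q_{1/2}>0$ by Lemma~\ref{lem:pencil}. The odd periodic functions correspond to $V_0\cap V_\pi$, so they contribute exactly one nonpositive eigenvalue, with eigenfunction $u_t$. Suppose that the even ones contributed three. The span of the three eigenfunctions would contain some $v\in V\setminus\{0\}$. Then $Q(v)=0$, so $v$ would lie in the radical, although $\ell_\pi(v)=0$. Hence $\lambda_4(0)>0$.
\end{proof}

\begin{Lemma}\label{lem:floquet}
Suppose that $\lambda_3(\frac12)>0$, $\lambda_4(0)>0$, and that $Q$ takes a negative value on $V$. Then $\lambda_2<0<\lambda_4$ on $\R$, and there is $\theta\in(0,\frac12)$ such that
\begin{itemize}
\item[(S1)] the zeros of $\lambda_3$ in $[0,\frac12]$ are exactly $0$ and $\theta$;
\item[(S2)] $\lambda_3'(\theta)>0$;
\item[(S3)] $\lambda_3(\xi)\le-c\xi^2$ for small $|\xi|$, with some $c>0$.
\end{itemize}
In particular, the kernel of $L$ in $X^0$ is spanned by the odd function $f_t$.
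\end{Lemma}

\begin{proof}
We have $q_{1/2}>0$. For $0<\xi'<\xi<\frac12$ we can write $q_{\xi'}=\beta q_\xi-(\beta-1)q_{1/2}$ with $\beta>1$. So for $j\ge3$, $\lambda_j(\xi)\le0$ implies $\lambda_j(\xi')<0$. By continuity it follows that $\lambda_4>0$ everywhere. By Lemma~\ref{lem:pencil}(iii), it also follows that $\lambda_3$ has exactly one zero $\theta$ in $(0,\frac12)$.

For $0<\xi<1$, the map $(v,v')\mapsto v+e^{i\pi\xi}v'$ identifies $\cH^\xi$ with the fixed space of pairs in $\cH\times\cH$ with $v|_{\Gamma_\pi}=0$ and $v'|_{\Gamma_0}=0$. The normalized null vector at $\xi=\theta$ is $Q$-orthogonal to $\C u_t$ and does not belong to $\C u_t$. Differentiating the simple eigenvalue and using $q_\theta(v,v')=0$, we obtain
$$
\lambda_3'(\theta)=-2\pi\sin(\pi\theta)\,Q(v,v')=\pi\tan(\pi\theta)\,q_{1/2}(v,v')>0 .
$$

It remains to study $\xi$ near $0$. Take $v\in V$ with $Q(v)<0$, and $h_0\in\cH$ with $\ell_0(h_0)=1$ and $\ell_\pi(h_0)=0$. By \eqref{eq:Qut}, $Q$ is negative definite on the span of $v$ and $u_t+\eta h_0$ for small $\eta>0$. By approximation, $Q$ is negative definite on a plane $U\subset\ker\ell_\pi$ of compactly supported functions. Hence $\lambda_2(0)<0$, and $\lambda_3(0)=0$ because $Lf_t=0$.

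Choose a compactly supported $h_1$ which is $Q$-orthogonal to $U$ and has $\ell_\pi(h_1)=-1$. For $h\in U$ and $\tau\in\R$, the function $\tilde v=e^{i\xi t}(h+\tau\eta\xi h_1)+i\tau u_t$ lies in $\cH^\xi$, and
$$
Q(\tilde v)=Q(h)+\tau^2\eta^2\xi^2Q(h_1)-2\tau^2\eta\,\xi\sin\pi\xi+\xi^2\int_D(h+\tau\eta\xi h_1)^2dx .
$$
For a fixed small $\eta>0$ and all small $\xi$, this is at most $-c(\|h\|_{\cH}^2+\tau^2\xi^2)$. The min-max principle gives (S3).
\end{proof}

\subsection{Continuation from the cylinder}
We regard $\cF$ as a real analytic map between the real even subspaces of $X^0\times\R$ and $Y^0$.

\begin{Proposition}\label{prop:arc}
There is a real analytic arc $[0,1]\ni s\mapsto P_s=(f_s,\kappa_s)$ such that $P_0=P_*$, $P_s\in\cP$ for $s>0$, and $\lambda_3<0$ on $(0,\frac12]$ at $P_1$.
\end{Proposition}

\begin{proof}
Let $\cP_*=\cP\cup\{P_*\}$, and let $\cK\subset\cP_*$ be the set where $\lambda_3(\frac12)\ge0$. We first show that $\cK$ is compact. The plane in Lemma~\ref{lem:unstable} meets $V_0$ nontrivially, so $\vp_0\ge c_0$ on $\cK\cap\cP$. By Lemma~\ref{lem:reg}, every sequence in $\cK\cap\cP$ subconverges to a solution, which lies in $\cK$ or has a constant profile $\rho$. In the second case, \eqref{eq:ell} shows that the functions $f_t/\|f_t\|$ subconverge to a nonzero odd element of the kernel, whose trace on $\{y=0\}$ has one sign on $(0,\pi)$. By \eqref{eq:cyl} and the monotonicity of $B$, this trace is a multiple of $\sin t$, and $\rho=\rho_*$.

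Next we describe $\cP_*$ near $\cK$. By Lemma~\ref{lem:apriori}(i), $\cP$ is open in the zero set of $\cF$. At a point of $\cK\cap\cP$, Lemma~\ref{lem:kernel} shows that $L$ is either invertible or has a range of codimension one which does not contain $\de_\kappa\cF=(0,0,-R^{m-1})$. So $D\cF$ is onto, and $\cP$ is locally an analytic curve. At $P_*$ we use \eqref{eq:cyl}, $B'(\rho_*)>0$ and the analytic form of the Crandall--Rabinowitz theorem \cite{CR}. As in \cite{FMW,MWW}, the nearby solutions with nonconstant profile lie on a single analytic curve, with $\vp=\rho(s)-s\cos t+O(s^2)$ in $C^2$. They belong to $\cP$ exactly for $s>0$.

Thus a neighbourhood of $\cK$ in $\cP_*$ is an analytic one-dimensional manifold whose only boundary point is $P_*$. The component of $P_*$ is a half-open arc, so it is not contained in the compact set $\cK$. We follow it up to a point with $\lambda_3(\frac12)<0$ and apply Lemma~\ref{lem:pencil}(ii).
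\end{proof}

\begin{Proposition}\label{prop:interval}
There is a nonempty open interval $I\subset(0,\frac12)$ with the following property. For every $\theta\in I$, some $(f^0,\kappa^0)\in\cP$ satisfies the conclusions of Lemma~\ref{lem:floquet} with this $\theta$. Moreover, along the local branch $\kappa\mapsto f^\kappa$ of even $2\pi$-periodic solutions through it,
\begin{itemize}
\item[(S4)] $\de_\kappa\lambda_3(\theta)\ne0$ at $\kappa=\kappa^0$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $s_*\in[0,1)$ be the largest $s$ such that $\lambda_3\ge0$ on $(0,\frac12]$ at $P_s$. At $P_{s_*}$ we have $\lambda_3>0$ on $(0,\frac12]$ and $\lambda_4(0)>0$. This follows from Lemmas~\ref{lem:pencil} and~\ref{lem:kernel} if $s_*>0$, and from \eqref{eq:Pstar} if $s_*=0$. Hence Lemma~\ref{lem:floquet} applies for all $s>s_*$ close to $s_*$. For these $s$ the arc is locally a graph over $\kappa$, and by (S2) the exponent $\theta(s)$ is smooth. Since $\lambda_3>0$ on $(0,\frac12]$ at $P_{s_*}$, we have $\theta(s)\to0$ as $s\to s_*$. So $d\theta/d\kappa\ne0$ on some open subarc, and there $\de_\kappa\lambda_3(\theta)=-\lambda_3'(\theta)\,d\theta/d\kappa\ne0$. We let $I$ be the image of this subarc under $\theta$.
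\end{proof}

\section{The linearization of $\cF$ at quasi-periodic functions}\label{s:qp}

\subsection{Preliminaries}
We fix an irrational $\theta\in I$ and a corresponding solution $(f^0,\kappa^0)$, with linearization $L^0$. Let $\psi$ span the kernel of $L^0$ in $X^\theta$, with $\psi(y,-t)=\overline{\psi(y,t)}$ and $(\cT\psi,\psi)=1$. We put
$$
\Theta(0):=1,\qquad\Theta(n):=\max_{1\le l\le|n|}\dist(l\theta,\Z)^{-1}\quad\text{for }n\ne0 .
$$
Then $\Theta(n)\ge|n|$, and every nonzero $\xi\in n\theta+\Z$ satisfies $|\xi|\ge1/\Theta(n)$.

We introduce an angle $\alpha\in\T$. For $\sigma\ge0$, let $X_\sigma$ be the space of series $w=\sum_{n\in\Z}w_ne^{in\alpha}$ with $w_n\in X^{n\theta}$ and
$$
\|w\|_\sigma:=\sum_ne^{\sigma|n|}|w_n|_\sigma<\infty,\qquad\text{where}\quad|w_n|_\sigma:=\sum_{k\ge0}\frac{\sigma^k}{k!}\|\de_t^kw_n\| .
$$
The space $Y_\sigma$ is defined in the same way. We write $\|w\|_\sigma'$ for the norm with the additional weight $\Theta(n)^2$. When $\sigma$ is lowered by $d$, the operators $\de_t$ and $\de_\alpha$ have norm at most $1/d$. The words \emph{even} and \emph{odd} now refer to $(t,\alpha)\mapsto(-t,-\alpha)$.

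The analogous spaces built on $H^3$ are Banach algebras, $\cL$ is rational, and $f^0$ is analytic. So there is $\bar\sigma>0$ such that $\cF:X_\sigma\times\C\to Y_\sigma$ is holomorphic and bounded on a ball around $(f^0,\kappa^0)$, uniformly for $\sigma\le\bar\sigma$. After decreasing $\bar\sigma$, we also have
\begin{equation}\label{eq:analytic}
|w|_\sigma\le C\bigl(|L^0w|_\sigma+\|w\|\bigr)\qquad\text{for }w\in X^\xi,\ \xi\in\R,\ \sigma\le\bar\sigma .
\end{equation}
To see this, apply \eqref{eq:ell} to $\de_t^kw$, multiply by $\sigma^k/k!$ and sum over $k\le k_0$. The commutators with the coefficients, and the $L^2$ terms with $k\ge1$, are at most $C\sigma$ times the left-hand side. They can be absorbed, and we let $k_0\to\infty$.

In particular $|\psi|_{\bar\sigma}<\infty$, and by the implicit function theorem $\kappa\mapsto f^\kappa\in X_{\bar\sigma}$ is holomorphic near $\kappa^0$. From now on $\bar\sigma/4\le\sigma\le\bar\sigma/2$, and constants do not depend on $\sigma$. We look for even zeros $\Psi$ of
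$$
\cG(\e,\Psi,\kappa):=\e^{-1}\cF(f^\kappa+\e\Psi,\kappa).
$$
This map extends holomorphically to $\e=0$, and it vanishes at $(0,\Psi^0,\kappa^0)$, where $\Psi^0:=\psi e^{i\alpha}+\overline\psi e^{-i\alpha}$. For $(\e,\Psi,\kappa)$ near this point, with $\Psi$ even, we write
$$
f=f^\kappa+\e\Psi,\quad E=\cG,\quad L=\de_\Psi\cG=\de_f\cF(f,\kappa),\quad Z=\de_\kappa\cG,\quad v_1=\de_tf,\quad v_2=\de_\alpha\Psi .
$$
A superscript $0$ indicates the value at $(0,\Psi^0,\kappa^0)$. Translation invariance in $t$ and $\alpha$ gives
\begin{equation}\label{eq:inv}
Lv_1=\e\,\de_tE,\qquad Lv_2=\de_\alpha E .
\end{equation}

For $\xi\in n\theta+\Z$ let $\se_\xi=e^{i\xi t+in\alpha}$; note that $\xi$ determines $n$. For scalar series $a=\sum a_\xi\se_\xi$ we use the norm
$$
\|a\|_\sigma:=\sum_ne^{\sigma|n|}\sup_{\xi\in n\theta+\Z}|a_\xi| .
$$
We fix a small $\delta>0$, in particular with $2\delta<\dist(\{\theta,2\theta\},\Z)$. Let $\Pi$ be the projection onto the frequencies $0<|\xi|<\delta$, and let $S_\sigma$ be its range. For each $n$ there is at most one such frequency. The products $v_i^0v_l^0$ only have frequencies in $\{0,\pm\theta,\pm2\theta\}+\Z$, and $v_1^0v_2^0$ has mean zero. So for suitable multiples $\gamma_l$ of $\cT v_l^0$ we have
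\begin{equation}\label{eq:gamma}
\Pi\la p\cdot\gamma,v_i^0\ra=p_i\qquad\text{for }p\in S_\sigma^2,\quad i=1,2,
\end{equation}
where $p\cdot\gamma=p_1\gamma_1+p_2\gamma_2$.

\subsection{Factorization of the linearized operator}
Let $A_{kl}$, $0\le k,l\le2$, be the second derivatives of $\cL$ with respect to $(f,f_y,f_t)$, and let $\mathsf pw=A_{20}w+A_{21}w_y+A_{22}w_t$. We denote by $w_\xi$ the coefficient of $\se_\xi$ in $w|_{y=1}$, and by square brackets the divided differences of the symbol $\Lambda$. For odd $v$ the zero frequency is absent, and we define the Wronskian
$$
\cW(v,w):=\int_0^1(w\,\mathsf pv-v\,\mathsf pw)\,dy-i\sum_{\zeta,\eta}\Lambda[-\zeta,\eta]\,v_\zeta w_\eta\,\se_{\zeta+\eta}.
$$
Lemma~\ref{lem:bessel}(ii) and the Cauchy--Schwarz inequality give $\|\cW(v,w)\|_\sigma\le C\|v\|_\sigma'\|w\|_\sigma$. Integrating by parts in $y$ and using that $\Lambda$ is even, we find
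\begin{equation}\label{eq:wronski}
\de_t\cW(v,w)=\la Lw,v\ra-\la Lv,w\ra .
\end{equation}
Since $f$ is even, $\cW(v,w)$ has the same parity as $w$. In particular, $\cW(v_i,v_l)$ has no zero frequency.

Let $w\in X_\sigma$, and let $b\in S_\sigma^2$ have finitely many frequencies. With $a=\de_t^{-1}b$ and $\chi=w+a_1v_1+a_2v_2$, we define
\begin{equation}\label{eq:MW}
M(b,w):=L\chi-\sum_la_lLv_l,\qquad W_i(b,w):=\Pi\Bigl(\cW(v_i,\chi)-\sum_la_l\cW(v_i,v_l)\Bigr).
\end{equation}
The small divisors in $\de_t^{-1}b$ cancel in these expressions.

\begin{Lemma}\label{lem:factor}
If $\|v_1\|_\sigma'$ and $\|v_2\|_\sigma'$ are finite, then $M$ and $W_i$ extend to bounded operators from $S_\sigma^2\times X_\sigma$ to $Y_\sigma$ and $S_\sigma$, respectively. They depend holomorphically on $(f,v_1,v_2)$ with respect to the norm $\|f\|_\sigma+\|v_1\|_\sigma'+\|v_2\|_\sigma'$, with local bounds independent of $\sigma$.
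\end{Lemma}

\begin{proof}
The terms containing $w$ have already been estimated. For scalar $a$ with $a_t=b$, and for odd $v$, the three components of $L(av)-aLv$ are
\begin{gather*}
A_{02}bv-\de_y(A_{12}bv)-\de_t(A_{22}bv)-b\,\mathsf pv,\qquad-A_{12}bv\big|_{y=0},\\
A_{12}bv\big|_{y=1}-i\sum\Lambda[\zeta,\zeta+\xi]\,b_\xi v_\zeta\,\se_{\zeta+\xi}.
\end{gather*}
If $v'$ is also odd, then
$$
\cW(v,av')-a\cW(v,v')=-b\int_0^1A_{22}vv'\,dy-\sum\Lambda[-\zeta,\eta+\xi,\eta]\,b_\xi v_\zeta v'_\eta\,\se_{\zeta+\eta+\xi}.
$$
Here $\zeta\in n\theta+\Z$ and $\eta\in n'\theta+\Z$ are nonzero. By Lemma~\ref{lem:bessel}(ii), the first divided difference is at most $C\Theta(n)$ in absolute value, and the second is at most $C\Theta(n)^2\Theta(n')^2$. For fixed $\xi$ and $n$, the first sum is $b_\xi\se_\xi$ times a Fourier multiplier of norm at most $C\Theta(n)$ applied to the trace of $v_ne^{in\alpha}$. For fixed $\xi,n,n'$, each coefficient of the second sum is bounded by $C\Theta(n)^2\Theta(n')^2|b_\xi|\|v_n\|\|v'_{n'}\|$. Summation gives the bounds. The formulas are holomorphic in $f$ and multilinear in the other arguments.
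\end{proof}

For an even $z\in S_\sigma^2$, we consider the operator
$$
\cA(b,w,p,\mu):=\bigl(M(b,w)+p\cdot\gamma+\mu Z,\ \ W(b,w)+\mu z\bigr),\qquad W=(W_1,W_2).
$$
It acts on even $(b,w)\in S_\sigma^2\times X_\sigma$, odd $p\in S_\sigma^2$ and $\mu\in\C$. Its values are even elements of $Y_\sigma\times S_\sigma^2$. Let $\cA^0$ be this operator at $(0,\Psi^0,\kappa^0)$ with $z=0$.

\begin{Lemma}\label{lem:inverse}
The operator $\cA^0$ has a right inverse $\cB$ which is bounded uniformly in $\sigma$ and commutes with complex conjugation.
\end{Lemma}

\begin{proof}
Let $(F,h)$ be even. We put $p_i=\Pi\la F,v_i^0\ra-\de_th_i$. The function $Z^0$ only has the modes $n=\pm1$, so $\Pi\la Z^0,v_i^0\ra=0$. By (S4), $(Z^0_1,\psi)=\de_\kappa\lambda_3(\theta)\ne0$. We can thus choose $\mu$ so that $G:=F-p\cdot\gamma-\mu Z^0$ satisfies $(G_1,\psi)=0$. By evenness $(G_{-1},\overline\psi)=0$, and by \eqref{eq:gamma}
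\begin{equation}\label{eq:compat}
\Pi\la G,v_i^0\ra=\de_th_i .
\end{equation}

We solve $L^0\chi_n=G_n$ for each $n$. For $n=0$ we take the even solution, and for $n=\pm1$ the solution which is $\cT$-orthogonal to the kernel. For all other $n$ the solution is unique by (S1). By compactness, $\|\chi_n\|\le C\|G_n\|$ if $|n|\le1$ or if $n\theta$ has distance at least $\delta$ from $\{0,\pm\theta\}+\Z$. The remaining indices form disjoint triples $n-1,n,n+1$ such that $n\theta+\Z$ contains some $\xi$ with $0<|\xi|<\delta$. We fix such a triple and put
$$
\mathsf m:=\|G_{n-1}\|+\|G_n\|+\|G_{n+1}\|+|h_{1,\xi}|+|h_{2,\xi}| .
$$

Let $\xi_0\in\{0,\pm\theta\}$. For $\xi'$ near $\xi_0$, let $\psi^{\xi'}$ be an eigenfunction for $\lambda_3(\xi')$ with $(\cT\psi^{\xi'},\psi^{\xi'})=1$. We take $\psi^\theta=\psi$ and $\psi^{-\theta}=\overline\psi$, while $\psi^0$ is a multiple of $v_1^0$. Since $\lambda_2<0<\lambda_4$, the operator $L^0$ is uniformly invertible on the $\cT$-orthogonal complement of $\psi^{\xi'}$. Hence
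\begin{equation}\label{eq:resolvent}
(L^0)^{-1}G'=\lambda_3(\xi')^{-1}(G',\psi^{\xi'})\,\psi^{\xi'}+O(\|G'\|)\qquad\text{for }G'\in Y^{\xi'},\ \xi'\ne\xi_0 .
\end{equation}
The frequencies of $\psi^{\xi_0}$ are bounded away from zero, so $L^0(e^{i\xi t}\psi^{\xi_0})=O(|\xi|)$. With a suitable choice of phase, it follows that
\begin{equation}\label{eq:eigenf}
\psi^{\xi_0+\xi}=e^{i\xi t}\psi^{\xi_0}+O(|\xi|).
\end{equation}

The coefficient of $\se_\xi$ in \eqref{eq:compat} for $v_1^0$ gives $(G_n,e^{i\xi t}v_1^0)=i\xi h_{1,\xi}$. So $(G_n,\psi^\xi)=O(|\xi|\mathsf m)$. By (S3), \eqref{eq:resolvent} and \eqref{eq:eigenf},
$$
\chi_ne^{in\alpha}=a_{1,\xi}\,\se_\xi v_1^0+O(\mathsf m)\qquad\text{with }|\xi a_{1,\xi}|\le C\mathsf m .
$$
Next, $v_2^0=i\psi e^{i\alpha}-i\overline\psi e^{-i\alpha}$. For $\beta_\pm=(G_{n\pm1},e^{i\xi t}\psi^{\pm\theta})$, \eqref{eq:compat} thus gives $\beta_--\beta_+=\xi h_{2,\xi}$. By (S2), $\lambda_3(\pm\theta+\xi)=\pm c\xi+O(\xi^2)$ with $c>0$. Therefore
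$$
\chi_{n+1}e^{i(n+1)\alpha}+\chi_{n-1}e^{i(n-1)\alpha}=a_{2,\xi}\,\se_\xi v_2^0+O(\mathsf m)\qquad\text{with }a_{2,\xi}=\frac{\beta_+}{ic\xi}.
$$

This defines a formal series $a$, linearly in $(F,h)$. As $\chi$ is even, we may replace $a$ by its odd part. Put $b=\de_ta$ and $w=\chi-a_1v_1^0-a_2v_2^0$. We have shown that
$$
\|b\|_\sigma+\sum_ne^{\sigma|n|}\|w_n\|\le C(\|F\|_\sigma+\|h\|_\sigma).
$$
Mode by mode we have $M(b,w)=G$, that is, $L^0w=G-M(b,0)$. So \eqref{eq:analytic} and Lemma~\ref{lem:factor} give the same bound for $\|w\|_\sigma$. By \eqref{eq:wronski}, the odd function $\cW(v_i^0,v_l^0)$ is constant and hence zero. By \eqref{eq:wronski} and \eqref{eq:compat}, we get $\de_tW_i(b,w)=\de_th_i$, and so $W(b,w)=h$. We have constructed a right inverse. Averaging it with its complex conjugate gives $\cB$.
\end{proof}

\section{Existence of exceptional domains}\label{s:ex}

\begin{Proposition}\label{prop:kam}
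Let $\theta\in I$ be irrational with $\sum_k2^{-k}\log\Theta(2^k)<\infty$. There is a holomorphic map $\e\mapsto(\Psi_\e,\kappa_\e)\in X_{\bar\sigma/4}\times\C$, defined near $0$, real for real $\e$, and equal to $(\Psi^0,\kappa^0)$ at $\e=0$, such that $\cG(\e,\Psi_\e,\kappa_\e)=0$.
\end{Proposition}

\begin{proof}
\emph{Step 1: Choice of parameters.} We adapt the truncations to the size of the error, in the spirit of the scheme of R\"ussmann described in \cite{Po}. Let $\vr_1>0$ be small and $\vr_{j+1}=\vr_j^{3/2}$. Let $n_j$ be the least $n\ge1$ with $\Theta(n)>1/\vr_j$, and let $T_j$ be the truncation to $|n|<n_j$. We put
$$
d_j=\frac{10\log(1/\vr_j)}{n_j},\qquad\sigma_1=\bar\sigma/2,\qquad\sigma_{j+1}=\sigma_j-d_j .
$$
Since $n_j\le2/\vr_j$, we have $d_j\ge\vr_j$. So from level $\sigma_j$ to level $\sigma_{j+1}$, the derivatives $\de_t$ and $\de_\alpha$ have norm at most $\vr_j^{-1}$, and $1-T_j$ has norm at most $\vr_j^{10}$. On scalar series without zero frequency, $\de_t^{-1}T_j$ has norm at most $\vr_j^{-1}$ at each fixed level.

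If $2^{k-1}<n_j\le2^k$, then $\log(1/\vr_j)\le\log\Theta(2^k)$. As the numbers $\log(1/\vr_j)$ form a geometric progression, we get
$$
\sum_jd_j\le60\sum_{2^k\ge n_1}2^{-k}\log\Theta(2^k).
$$
This is less than $\bar\sigma/4$ if $\vr_1$ is small.

\emph{Step 2: The Newton step.} Suppose that at step $j$ we have $(\Psi,\kappa)$ with $\Psi$ even. We drop the index $j$ and put $z_i=\de_t^{-1}T\Pi\la Z,v_i\ra$. We assume that
\begin{equation}\label{eq:induction}
\|E\|_\sigma\le\vr^{10},\qquad|\e|+|\kappa-\kappa^0|+\|\Psi-\Psi^0\|_\sigma+\sum_i\|v_i-v_i^0\|_\sigma'+\|z\|_\sigma\le\eta_0 .
\end{equation}
Here $\eta_0$ is a small constant, independent of $\vr_1$ and $j$. By Lemmas~\ref{lem:factor} and~\ref{lem:inverse}, we can choose it so that $\cA$ has the uniformly bounded right inverse $\cB(\cA\cB)^{-1}$. By \eqref{eq:gamma}, we can also arrange that $p\mapsto(\Pi\la p\cdot\gamma,v_i\ra)_i$ is uniformly invertible at all levels between $\bar\sigma/4$ and $\sigma$.

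Let $h_i=-\de_t^{-1}T\Pi\la E,v_i\ra$. With the right inverse we solve
\begin{equation}\label{eq:newton}
\cA(b,w,p,\mu)=(-E,h),
\end{equation}
and we put $a=\de_t^{-1}Tb$ and $\chi=w+a_1v_1+a_2v_2$. At level $\sigma$, the quantities $b,w,p,\mu$ are $O(\vr^9)$, while $a$ and $\chi$ are $O(\vr^8)$. The new approximation is
$$
(\Psi_+,\kappa_+):=(\Psi+T\chi,\ \kappa+\mu).
$$

All the following estimates are at level $\sigma_{j+1}$. We have $b-Tb=O(\vr^{19})$, and $Lv_i=O(\vr^9)$ by \eqref{eq:inv}. The first component of \eqref{eq:newton} and \eqref{eq:MW} give
\begin{equation}\label{eq:first}
E+L\chi+\mu Z=-p\cdot\gamma+O(\vr^{17}).
\end{equation}
By \eqref{eq:wronski}, $T\cW(v_i,v_l)=O(\vr^8)$. Also $(1-T)\cW(v_i,v_l)=O(\vr^{10})$. So the second component of \eqref{eq:newton} gives
$$
\Pi\cW(v_i,\chi)+\mu z_i-h_i=O(\vr^{16}).
$$
We apply $\de_t$, which is bounded on the range of $\Pi$, and use \eqref{eq:wronski}. Since $\la Lv_i,\chi\ra=O(\vr^{17})$ and $(1-T)\la E+\mu Z,v_i\ra=O(\vr^{19})$, we obtain
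$$
\Pi\la E+L\chi+\mu Z,v_i\ra=O(\vr^{16}).
$$
Comparing with \eqref{eq:first}, we see that $p=O(\vr^{16})$, and so $E+L\chi+\mu Z=O(\vr^{16})$. Finally, $\chi-T\chi=O(\vr^{18})$, and the quadratic Taylor remainder of $\cG$ is $O(\vr^{16})$. The new error is therefore at most $C\vr^{16}\le\vr^{15}=\vr_{j+1}^{10}$, provided that $\vr_1$ is small.

\emph{Step 3: Convergence.} In Step 2, $\Psi$ and $\kappa$ change by $O(\vr^8)$. The $v_i$ change by $O(\vr^7)$, and by $O(\vr^5)$ in the weighted norm, since $\Theta(n)\le1/\vr$ for $|n|<n_j$. Hence $Y_i:=\Pi\la Z,v_i\ra$ changes by $O(\vr^7)$, and $z_i$ changes by
$$
\de_t^{-1}T_{j+1}(Y_{i,+}-Y_i)+\de_t^{-1}T_{j+1}(1-T_j)Y_i=O(\vr^{7-3/2}).
$$
So the second expression in \eqref{eq:induction} increases by at most $C\vr_j^5$. We fix $\vr_1$ so small that also $C\sum\vr_j^5\le\eta_0/2$, and we start from $(\Psi^0,\kappa^0)$. Initially both expressions in \eqref{eq:induction} are $O(|\e|/\vr_1)$. Thus \eqref{eq:induction} holds at every step if $\e$ lies in a small complex disc, and the iterates converge uniformly in $X_{\bar\sigma/4}\times\C$ to a zero of $\cG$. Each iterate is holomorphic in $\e$ and real for real $\e$. For $\e=0$ the iteration is stationary.
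\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
First let $\omega=(1,\theta)$ with $\theta\in I$. The Bruno condition for $\omega$ implies the hypothesis of Proposition~\ref{prop:kam}. For small real $\e$ and each fixed $\alpha$, the function $f=f^{\kappa_\e}+\e\Psi_\e$ is admissible, and $\kappa_\e>0$. By Lemma~\ref{lem:equiv}, its profile defines an exceptional domain. This profile has the form
$$
R-f(0,t,\alpha)=\sum_{j,n}c_{j,n}(\e)\,e^{i(j+n\theta)t+in\alpha}=:\Phi_\e(t,\theta t+\alpha),
$$
with holomorphic coefficients satisfying $|c_{j,n}(\e)|\le Ce^{-\bar\sigma(|n|+|j+n\theta|)/4}$. So $\Phi_\e(x)$ is real analytic in $(\e,x)$. Varying $\alpha$ and translating in $t$, we obtain all the profiles $\Phi_\e(x+t\omega)$.

The profile of $f^0$ is even and increasing on $(0,\pi)$, so $c_{1,0}(0)\ne0$. Since $\psi|_{y=0}\not\equiv0$, there is $j$ with $c_{j,1}'(0)\ne0$. Hence $1$ and $j+\theta$ are Fourier exponents for small $\e\ne0$. This proves (ii).

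Now let $\omega$ be any Bruno vector. Choose integers with $q>0$, $p/q\in I$ and $p'q-pq'=1$. For $n\in\Z$, the vector
$$
\omega'=\bigl(q(\omega_2+n\omega_1)+q'\omega_1,\ \ p(\omega_2+n\omega_1)+p'\omega_1\bigr)
$$
equals $A\omega$ with $A\in GL_2(\Z)$, so it is again a Bruno vector. If $n\omega_1$ is large and positive, then $\omega_1'>0$ and $\theta:=\omega_2'/\omega_1'\in I$. Let $\Phi_\e$ be the family constructed for $(1,\theta)$. Since dilates of exceptional domains are exceptional, $\Phi_\e(Ax)/\omega_1'$ is the required family for $\omega$.

Finally, let $N=3$, and extend $u$ by zero. Then $\Delta u$ is the surface measure of $\de\Omega_\vp$. Since $\vp$ and $\vp'$ are bounded, a ball of radius $\rho$ has measure at most $C\min\{\rho,\rho^2\}$. So the integral \eqref{eq:pot} converges and grows at most logarithmically. By \eqref{eq:ext} the same growth bound holds for $u$. Hence the entire harmonic function $u+U_\vp$ is constant, and $U_\vp$ is constant in $\R^3\setminus\Omega_\vp$.
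\end{proof}

For Theorem~\ref{thm2} we use the following bifurcation theorem for potential operators, see \cite{CL} and \cite[Section II.7]{Ki}. Let $J_s$ be a smooth family of functions on $\R^d$ with the critical point $0$. Suppose that this point is nondegenerate for $s\ne\bar s$ near $\bar s$, with different Morse indices on the two sides of $\bar s$. Then $(\bar s,0)$ is a limit of pairs $(s,x)$ with $x\ne0$ and $\nabla J_s(x)=0$. By a Lyapunov--Schmidt reduction, which preserves the variational structure and the jump of the index, the theorem applies to the functional below.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Along the arc of Proposition~\ref{prop:arc}, let $\bar s\in(0,1)$ be the infimum of the $s$ with $\lambda_3(1/k)<0$. The Fredholm operator $L:X^{1/k}\to Y^{1/k}$ is analytic in $s$ and invertible at $s=0$. So it is invertible for all but finitely many $s$. Its Morse index is $2$ just before $\bar s$ and at least $3$ just after $\bar s$. By Lemma~\ref{lem:pencil}, at $s=\bar s$ the operator $L$ is invertible on $X^{j/k}$ for $1<j\le k/2$.

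On real even $2\pi k$-periodic functions near $f_s$, consider
$$
J_s(f):=\Bigl[\int_0^1\cL\,dy+\bigl(\tfrac12f\Lambda f-R^{m-1}\kappa_sf\bigr)\big|_{y=1}\Bigr]+\frac\beta2\bigl[(f-f_s)|_{y=1}\bigr]^2,
$$
where $[\,\cdot\,]$ is the mean in $t$. Then $f_s$ is a critical point, and every nearby critical point is a solution for some $\kappa$ close to $\kappa_s$. We take $\beta=0$ if $L$ has no even kernel in $X^0$ at $\bar s$, and $\beta=1$ otherwise. In both cases the Hessian at $\bar s$ is nondegenerate on even $2\pi$-periodic functions. Indeed, let $\beta=1$ and let $w$ be a null vector. Testing with the even kernel of $L$ and using Lemma~\ref{lem:kernel}, we get $[w|_{y=1}]=0$. Hence $Lw=0$, and $w=0$ by the same lemma.

The Hessian splits according to the exponents $j/k$, $0\le j\le k/2$. For $k\ge3$ it follows that its index jumps at $\bar s$. For $k=2$, the space $X^{1/2}$ splits into the functions that are even about $t=0$ and those that are even about $t=\pi$. The index jumps on one of the two parts, and after a translation by $\pi$ we may assume it is the first. The bifurcation theorem gives critical points $f\ne f_s$ of $J_s$ with $(s,f)$ arbitrarily close to $(\bar s,f_{\bar s})$.

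By Lemma~\ref{lem:apriori}(i), their profiles have exactly $k$ necks modulo $2\pi k$. So the minimal period of such a profile is $2\pi k'$ with a divisor $k'$ of $k$. By unique continuation, $f$ has the same period. If $k'<k$, the exponents $\pm1/k$ do not occur among $2\pi k'$-periodic functions. The Hessian at $\bar s$ is then nondegenerate on the even functions of this period, and the implicit function theorem gives $f=f_s$. Hence $k'=k$. The domain is exceptional by Lemma~\ref{lem:equiv}, and the electrostatic property follows as in the proof of Theorem~\ref{thm1}.
\end{proof}

\appendix
\section{Estimates for a quotient of modified Bessel functions}

\begin{Lemma}\label{lem:bessel}
\begin{itemize}
\item[(i)] The function $B$ is continuous on $[0,\infty)$ and smooth on $(0,\infty)$, with $B'>0$ and $B(x)=x+O(1)$. Its derivatives are bounded on $[1,\infty)$.
\item[(ii)] If $0<d\le1$, $|x|\ge d$, $|z|\ge d$ and $y\in\R$, then
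$$
|\Lambda[x,y]|\le Cd^{-1},\qquad|\Lambda[x,y,z]|\le Cd^{-2}.
$$
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The behaviour at $0$ and at $\infty$ follows from the classical expansions of $K_{(m-1)/2}$, which may be differentiated, see \cite{Ol}. Since $\sk''+\frac mx\sk'=\sk$, we have
$$
B(x)=\min\Bigl\{\int_1^\infty(h'^2+x^2h^2)r^m\,dr:\ h(1)=1\Bigr\},
$$
with the minimizer $h(r)=\sk(xr)/\sk(x)$. Hence $B'(x)=2x\int_1^\infty h^2r^m\,dr>0$.

(ii) The equation for $\sk$ gives $xB'=B^2-(m-1)B-x^2$. So $xB'$ and $x^2B''$ are bounded on $(0,1]$, and $|\Lambda^{(j)}(\xi)|\le C\max\{1,|\xi|^{-j}\}$ for $j=1,2$. With a cut-off function we write $\Lambda=\Lambda_1+\Lambda_2$, where $\Lambda_1$ is supported in $(-d/2,d/2)$ with $|\Lambda_1|\le C$, and $\Lambda_2$ is smooth with $|\Lambda_2^{(j)}|\le Cd^{-j}$ for $j=1,2$. For $\Lambda_2$ the claim follows from the mean value theorem. The divided differences of $\Lambda_1$ vanish unless $|y|<d/2$. In that case they equal $\Lambda_1(y)/(y-x)$ and $\Lambda_1(y)/((y-x)(y-z))$, and the claim follows again.
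\end{proof}

\end{document}
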